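# Selberg integrals for all simple Lie algebras: the Mukhin–Varchenko conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mukhin and Varchenko conjectured that the integral of the master function of a tensor product is a product of gamma functions whenever the space of singular vectors is one-dimensional. We prove this, with integration over a chain, for every simple Lie algebra and all pairs of irreducible generalized Verma modules, including all pairs of finite-dimensional irreducible modules. We also evaluate the determinant of the logarithmic periods in any multiplicity. The proof turns a period matrix into a map from the classical BGG resolution to the quantum one.

## 1. Introduction

### 1.1. The problem and previous results

Let $\mathfrak g$ be a complex simple Lie algebra with positive roots $R^+$ and simple roots $\alpha_1,\dots,\alpha_r$. Put $d_\alpha=(\alpha,\alpha)/2$, normalized to be $1$ on short roots. Write $d_i=d_{\alpha_i}$ and $\lambda_i=\langle\lambda,\alpha_i^\vee\rangle$.

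Fix weights $\lambda,\mu$ and $\beta=\sum k_i\alpha_i$, where $k_i\in\mathbb Z_{\ge0}$. Put $k=\sum k_i$ and $\nu=\lambda+\mu-\beta$. For a word $u=(u_1,\dots,u_k)$ containing each $i$ exactly $k_i$ times, set
$$\int_{\Delta_u}\Phi^s\,dt=\int\limits_{0<t_1<\dots<t_k<1}\prod_a t_a^{-s(\lambda,\alpha_{u_a})}(1-t_a)^{-s(\mu,\alpha_{u_a})}\prod_{a<b}(t_b-t_a)^{s(\alpha_{u_a},\alpha_{u_b})}\,dt .$$
This converges for small $s=1/\kappa$. A *chain* is a combination $C=\sum_u C(u)\Delta_u$.

Let $V_1,V_2$ have highest weights $\lambda,\mu$. Mukhin and Varchenko [MV, Conjecture 1] conjectured that if the singular vectors of weight $\nu$ in $V_1\otimes V_2$ form a line, then the integral of $\Phi^s$ over a suitable domain is a rational number times a ratio of products of gamma functions.

We use the formulation of [FW, W1], in which the domain is a chain. The original text asks for a single simplex, which is too restrictive. For $\mathfrak{sl}_4$, generic Verma modules and $\beta=\alpha_1+\alpha_3$, the integral over either simplex specializes to
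$$\int_{0<x<y<1}x^{a-1}(1-x)\,y^{b-1}(1-y)^{c-1}dx\,dy=\frac{\Gamma(a+b)\Gamma(c)}{\Gamma(a+b+c+1)}\cdot\frac{a+b+c+ac}{a(a+1)} .$$
This vanishes on an irreducible quadric, so it is not a product of gamma functions of affine-linear arguments.

To my knowledge, the best previous results are the following.

- For $\mathfrak{sl}_2$ the conjecture is Selberg's formula. Mukhin and Varchenko treated a Verma module times the vector representation of $\mathfrak{sl}_n$.
- Tarasov and Varchenko [TV] for $\mathfrak{sl}_3$, and Warnaar [W1] for $\mathfrak{sl}_n$, treated the case where one highest weight is a multiple of the first or last fundamental weight. Other type $A$ integrals appear in [W2, ARW].
- Mimachi and Takamuki [MT] treated vector representations in types $B,C,D$.
- For weight spaces of $\mathfrak{sl}_n$-modules, Markov and Varchenko [MaV] obtained the determinant of the hypergeometric solutions up to an undetermined periodic factor.

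### 1.2. Modules and chains

Fix $I,J\subset\{1,\dots,r\}$. Assume $\lambda_i\in\mathbb Z_{\ge0}$ for $i\in I$ and $\mu_j\in\mathbb Z_{\ge0}$ for $j\in J$. The other coordinates are complex *free parameters*.

Let $V_1$ be the Verma module $M_\lambda$ modulo the submodule generated by the vectors $f_i^{\lambda_i+1}v_\lambda$, $i\in I$. Define $V_2$ from $\mu,J$ in the same way. Thus $V_1$ is finite-dimensional if $I$ is everything, and a Verma module if $I=\emptyset$. We normalize $(e_i,f_i)=1$.

Put $q=e^{\pi i s}$. Let $\mathcal A\subset\mathbb Q(q+q^{-1})$ consist of the functions whose poles in $\mathbb C^*$ are roots of unity other than $1$. It is a principal ideal domain. Its units are the nonzero rational multiples of products of factors $\big(\sin\frac{\pi ns}2/\sin\frac{\pi s}2\big)^{\pm1}$, so they are themselves gamma products.

Let $U$ be the $\mathcal A$-algebra generated by $f_1,\dots,f_r$ with the quantum Serre relations, and put
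$$H=\Big(U\Big/\Big(\sum_{i\in I}f_i^{\lambda_i+1}U+\sum_{j\in J}Uf_j^{\mu_j+1}\Big)\Big)_\beta .$$
A chain is *admissible* if $f_{u_1}\cdots f_{u_k}\mapsto C(u)$ defines an $\mathcal A$-linear map $H\to\mathcal A$. This is a finite linear system that does not involve the free parameters.

A subscript $s$ denotes specialization at $s$, so $U_0=U(\mathfrak n_-)$. For $\varphi\in U_{0,\beta}^*$, define a vector of the contragredient module $M_\lambda^*\otimes M_\mu^*$ by
$$\psi_\varphi(f_{u_j}\cdots f_{u_1}v_\lambda\otimes f_{u_{j+1}}\cdots f_{u_k}v_\mu)=(-1)^j\varphi(f_{u_1}\cdots f_{u_k}).$$
This identifies $H_0^*$ with the singular vectors of weight $\nu$ in $V_1^*\otimes V_2^*$. Put $m=\dim H_0$. For irreducible $V_1,V_2$, the hypothesis of the conjecture is $m=1$.

### 1.3. Results

Let $K$ be Kostant's partition function. Let $W_I$ and $R_I^+$ be the Weyl group and the positive roots generated by $I$. Write $\varepsilon$ for the sign character and $w\cdot\xi=w(\xi+\rho)-\rho$. Put
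$$c(\xi,\eta,\zeta)=\sum_{w\in W_I,\ w'\in W_J}\varepsilon(w)\varepsilon(w')\,K(w\cdot\xi+w'\cdot\eta-\zeta),$$
$$\gamma(x)=\Gamma(1-sx),\qquad \ell_{\alpha,n}(\lambda)=(\lambda+\rho,\alpha)-nd_\alpha,\qquad N_\beta=\prod_i\gamma(d_i)^{k_i},$$
$$A^I_{\alpha,n}(\lambda)=\begin{cases}\gamma(\ell_{\alpha,n}(\lambda))/\gamma(nd_\alpha)&\alpha\notin R_I^+,\\ 1/\gamma(nd_\alpha)&\alpha\in R_I^+,\ n<\langle\lambda+\rho,\alpha^\vee\rangle,\\ 1&\text{otherwise,}\end{cases}\qquad B_{\alpha,n}(\nu)=\frac{\gamma(nd_\alpha)}{\gamma((\nu+\rho,\alpha)+nd_\alpha)} .$$
Define the finite product
$$G(\lambda,\mu)=N_\beta^{\,c(\lambda,\mu,\nu)}\prod_{\alpha\in R^+,\ n\ge1}A^I_{\alpha,n}(\lambda)^{c(\lambda-n\alpha,\mu,\nu)}\,A^J_{\alpha,n}(\mu)^{c(\lambda,\mu-n\alpha,\nu)}\,B_{\alpha,n}(\nu)^{c(\lambda,\mu,\nu+n\alpha)} .$$

In §3 we define a period map $P$. Its matrix entries are the logarithmic integrals that solve the Knizhnik–Zamolodchikov (KZ) equation. All identities below hold for small $s$.

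**Theorem 1.** *Let $m\ge1$. Then $H$ is free of rank $m$, and $P$ induces a map $H_0\to H_s$. In a suitable basis of $H$, independent of the free parameters, its determinant is $G(\lambda,\mu)$.*

On $V_1^*\otimes V_2^*$, put $e^{(2)}=\sum_i1\otimes e_i$ and $\Lambda=\frac12(\mathrm{Cas}-(\nu,\nu+2\rho))$, where $\mathrm{Cas}$ is the Casimir operator. Put $\operatorname{vol}C=\frac1{k!}\sum_uC_0(u)$.

**Theorem 2 (the conjecture).** *Let $m=1$. The admissible chains have a generator $C$, independent of the free parameters, such that*
$$\int_C\Phi^s\,dt=G(\lambda,\mu)\,Q(s),$$
*where*
$$Q(s)=\Big\langle (k-s\Lambda)^{-1}e^{(2)}\cdots(2-s\Lambda)^{-1}e^{(2)}(1-s\Lambda)^{-1}e^{(2)}\psi_{C_0},\ v_\lambda\otimes v_\mu\Big\rangle .$$
*The function $Q$ is rational, and $Q(0)=\operatorname{vol}C$ is a nonzero rational number. Consequently, for each $\lambda,\mu$,*
$$\int_C\Phi^s\,dt=\operatorname{vol}C\cdot\prod_j\Gamma(n_j+a_js)^{\pm1},\qquad n_j\in\{1,2\},\ a_j\in\mathbb C .$$

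When one module is a Verma module, $Q$ factors in closed form. Define $\rho^\vee$ by $(\rho^\vee,\alpha)=\operatorname{ht}\alpha$.

**Theorem 3.** *Let $I=\emptyset$ and $m=1$, that is, let $\mu-\beta$ have multiplicity one in $V_2$. Let $\Sigma$ be the set of $(\alpha,n)\in R^+\times\mathbb Z_{>0}$ such that $\mu-\beta+n\alpha$ is a weight of $V_2$. Then, for all $\lambda$,*
$$\int_C\Phi^s\,dt=\operatorname{vol}C\cdot G(\lambda-\kappa\rho^\vee,\mu)\prod_{(\alpha,n)\in\Sigma}\frac{\operatorname{ht}\alpha}{\operatorname{ht}\alpha-s\,\ell_{\alpha,n}(\lambda)} .$$

Here $\beta$ is kept fixed when $\lambda$ is shifted. Theorem 3 already covers the settings of [MV, TV, W1, MT], and it applies in all types.

**Scope.** When $I$ and $J$ are both nonempty, some of the $a_j$ in Theorem 2 come from the zeros of the explicit function $Q$. I do not prove that these are rational affine-linear functions of the weights. The generator $C$ is normalized by determinants of the finite complexes in §4; any other generator differs by a unit and also gives a gamma product. Irreducible modules that are not generalized Verma modules are not treated.

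### 1.4. Method

The paper [SV2] treats one integration variable for $\widehat{\mathfrak{sl}}_2$. There a singular vector is obtained as a limit in which a vanishing resonance factor cancels a pole of the inverse Shapovalov form. Lemma 5 performs a similar limit on periods in many variables. It shows that $P$ sends classical singular vectors to quantum ones, with a computable gamma factor. Section 5 follows the other half of [SV2], reducing a non-logarithmic form to logarithmic ones with resonance denominators.

The integrals of §2 and their integration by parts come from string theory [MSS]. The loop computation goes back to [KLT, V]. The degree count in §6 is modeled on Kumar's criterion for rational smoothness [Ku].

## 2. A universal period matrix

Label the variables $1,\dots,k$, and put $t_0=0$, $t_{k+1}=1$. Let $\Psi=\prod_{0\le a<b\le k+1}|t_a-t_b|^{x_{ab}}$, with independent exponents $x_{ab}=x_{ba}$.

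Extend each ordering $\sigma$ of the labels by putting $0$ first and $k+1$ last. Let $\Delta_\sigma$ be the simplex on which the $t_a$ increase in this order. Define
$$X_a^-=\sum_{b<_\sigma a}\frac{x_{ab}}{t_a-t_b},\qquad X_a^+=\sum_{b>_\sigma a}\frac{x_{ab}}{t_b-t_a},\qquad \eta_{\sigma,j}=\prod_{l\le j}X^-_{\sigma_l}\prod_{l>j}X^+_{\sigma_l}\quad(0\le j\le k).$$
For $\operatorname{Re}x_{ab}>1$, put
$$p_{\tau\sigma}(x)=\int_{\Delta_\tau}\Psi\,\eta_{\sigma,j}\,dt .$$
This is independent of $j$. Indeed, $\partial_a\log\Psi=X_a^--X_a^+$, and the factors with $l\ne j$ do not involve $t_{\sigma_j}$. So $\Psi(\eta_{\sigma,j}-\eta_{\sigma,j-1})$ is the derivative of a function vanishing on the boundary.

**Lemma 4.** *The matrix $p$ extends meromorphically to all $x$. There is $M=M(k)$ such that, for all small $\epsilon>0$:*

1. *$p$ is holomorphic and polynomially bounded on $T=\{\operatorname{Re}x_{ab}>-\epsilon\}$.*
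2. *If all $|x_{ab}|<\epsilon$, and each $x_{0a}$ is replaced by $x_{0a}+zb_a$ with $b_a>0$, then $p=O(z^{M\epsilon})$ as $z\to+\infty$.*

*Proof.* Divide $\Delta_\tau$ into sectors by ordering the $k+1$ gaps between consecutive points as $h_0\ge\dots\ge h_k$. Use the coordinates $y_i=h_i/h_{i-1}\in[0,1]$. Each $|t_a-t_b|$ is a squarefree monomial in $y$ times a positive analytic function on the closed cube.

At $y_i=0$, certain sets $S$ of consecutive points merge. Call them clusters. No cluster contains both $0$ and $k+1$. Let $L_i$ be the sum of the $x_{ab}$ over pairs in a common cluster. This linear form determines the clusters.

Each term of $\eta_{\sigma,j}$ is a product over the edges of a forest, with one edge leaving each of $1,\dots,k$. Its integrand is $\prod y_i^{L_i+n_i-1}$ times an analytic function. Here
$$n_i=\sum_S\big(|S|-1-\#\{\text{edges inside }S\}\big)\ge0 .$$
Repeated integration by parts gives the meromorphic continuation. The only possible poles in $T$ are simple poles on $L_i=0$, arising from terms with $n_i=0$.

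Given such a hyperplane, pick one of its clusters $S$. Let $j$ be the position in $\sigma$ of the first element of $S$. Neither the first nor the last element of $S$ then sends an edge into $S$. So $n_i\ge1$ in every term, and this pole is absent. Since $p$ is independent of $j$, it is holomorphic on $T$.

For the bounds, take $j=0$ and work first with $2\epsilon$ in place of $\epsilon$. Multiply $p$ by all the forms $L_i$ that occur with $n_i=0$. By the previous paragraph, none of them involves the $x_{0a}$. Integrate by parts once in each $y_i$ with $n_i=0$. Every resulting integrand is $\Psi$ times a polynomial in $x$ with bounded coefficients, and $|\Psi|\le\mathrm{const}\cdot\prod y_i^{-M\epsilon}$. This gives polynomial growth.

In (2), a sector contributes an exponentially small amount unless its largest gap is the one at $0$. In that case $\prod t_a^{zb_a}\le(1+y_1)^{-bz}$, where $b=\min b_a$, and every $\log t_a$ is divisible by $y_1$. Up to exponentially small terms, the contribution is bounded by a constant times
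$$\int_0^1(1+z)(1+zy)^k(1+y)^{-bz}y^{-M\epsilon}\,dy=O(z^{M\epsilon}).$$
Finally, dividing by the forms $L_i$ preserves both bounds on the smaller domain, by the maximum principle on small discs. ∎

Put
$$\pi_\tau=\frac1{t_{\tau_1}(t_{\tau_2}-t_{\tau_1})\cdots(t_{\tau_k}-t_{\tau_{k-1}})} .$$
For a tree rooted at $0$, partial fractions give the standard identity
$$\prod_a\frac1{t_a-t_{\mathrm{parent}(a)}}=\sum_\tau\pi_\tau, \tag{1}$$
where $\tau$ runs over the orderings in which parents precede their children.

Let $x_a(\sigma,\tau)$ be the sum of the $x_{ab}$ over all $b$, including $0$, that precede $a$ in both $\sigma$ and $\tau$. Define symmetric matrices
$$S_{\sigma\tau}=\prod_{a=1}^k x_a(\sigma,\tau),\qquad \tilde S_{\sigma\tau}=\prod_{a=1}^k\frac{\sin\pi x_a(\sigma,\tau)}{\pi}.$$
Then (1) gives
$$\eta_{\sigma,k}=\sum_\tau S_{\tau\sigma}\pi_\tau,\qquad \sum_\tau\pi_\tau=\frac1{t_1\cdots t_k}. \tag{2}$$

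**Lemma 5 (the resonance limit).** *Suppose $x\in T$ is symmetric in the labels $1,\dots,n$, with $x_{ab}=2\delta$ and $x_{0a}=-(n-1)\delta$ for these labels. Let $\sigma=(1,\dots,n,\sigma')$. Let $\bar p_\tau$ be the average of $p_{\tau\sigma}$ over permutations of the first $n$ entries of $\sigma$.*

*Then $\bar p_\tau=0$ unless $\tau$ consists of a permutation of $1,\dots,n$ followed by some $\tau'$. In that case*
$$\bar p_\tau=\frac{g_n(\delta)}{n!}\,p'_{\tau'\sigma'},\qquad g_n(\delta)=\frac{\Gamma(1-\delta)^n}{\Gamma(1-n\delta)}\prod_{j=1}^n\frac{j\sin\pi\delta}{\sin\pi j\delta}.$$
*Here $p'$ is the matrix for the remaining labels, with $x_{0b}$ replaced by $x_{0b}+nx_{1b}$.*

*Proof.* By analyticity, we may take $\delta<0$ small and all the other exponents large and real. Move off the resonance by setting $x_{0a}=\xi>-(n-1)\delta$ for $a\le n$.

For $n$ labels with these exponents, $\sum_\sigma S_{\tau\sigma}=n!\prod_{j=0}^{n-1}(\xi+j\delta)$. This follows by induction, inserting the last label of $\tau$ in all $n$ positions. Using $\eta_{\sigma,n}$ and (2), we get
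$$\bar p_\tau=\prod_{j=0}^{n-1}(\xi+j\delta)\int_{\Delta_\tau}\frac{\Psi}{t_1\cdots t_n}\prod_{l>n}X^+_{\sigma_l}\,dt .$$
Consider the positive symmetric measure
$$\prod_{j=0}^{n-1}(\xi+j\delta)\prod_{a\le n}t_a^{\xi-1}\prod_{a<b\le n}|t_a-t_b|^{2\delta}\,dt_1\cdots dt_n$$
on $[0,1]^n$. By Selberg's formula its mass is
$$\prod_{j=0}^{n-1}\frac{\Gamma(1+\xi+j\delta)\,\Gamma(1+j\delta)\,\Gamma(1+(j+1)\delta)}{\Gamma(1+\xi+(n+j-1)\delta)\,\Gamma(1+\delta)} .$$
As $\xi\downarrow-(n-1)\delta$, this tends to $g_n(\delta)$ by the reflection formula. By homogeneity, $[0,h]^n$ carries the fraction $h^{n(\xi+(n-1)\delta)}$ of the mass. So the measure concentrates at the origin. The rest of the integrand is continuous on $[0,1]^k$, and the assertion follows. ∎

Applying the case $n=1$ repeatedly gives $p(0)=\mathrm{Id}$.

**Loops.** Take $k$ nested counterclockwise loops around $0$, based at $1$. Require that they have distinct tangent rays at $1$, are otherwise disjoint, and each cross the real axis at just one other point. Let $\oint_\sigma$ be $(2\pi i)^{-k}$ times the integral in which $t_{\sigma_j}$ runs over the $j$-th loop from the inside. Use the branch that agrees with $\Psi$ when all variables are negative.

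Collapse the loops onto $[0,1]$, innermost first. Over $\Delta_\tau$, the two sides of the loop of $t_a$ have opposite orientations and phases $e^{\pm\pi i x_a(\sigma,\tau)}$. Hence
$$\oint_\sigma\Psi\phi\,dt=\sum_\tau\tilde S_{\sigma\tau}\int_{\Delta_\tau}\Psi\phi\,dt \tag{3}$$
for large $\operatorname{Re}x$ and rational $\phi$ with poles on the hyperplanes $t_a=t_b$. With $Y_{\sigma\tau}=\oint_\sigma\Psi\pi_\tau\,dt$, equations (2) and (3) give
$$\tilde S\,p=Y\,S. \tag{4}$$
The loop integrals converge as soon as the $\operatorname{Re}x_{a,k+1}$ are large, for arbitrary $x_{0a}$ and $\operatorname{Re}x_{ab}>-\epsilon$ otherwise. So these identities continue to that region.

## 3. The determinant for two Verma modules

Attach simple roots $\alpha(a)$ to the labels, with sum $\beta$, and specialize
$$x_{0a}=-s(\lambda,\alpha(a)),\qquad x_{a,k+1}=-s(\mu,\alpha(a)),\qquad x_{ab}=s(\alpha(a),\alpha(b)).$$
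By analyticity, it suffices to treat small irrational $s$.

An ordering $\sigma$ determines a word $u(\sigma)$, and hence a monomial $f_{u(\sigma)}$ in the free algebra $F=\mathbb C\langle f_1,\dots,f_r\rangle$. Our matrices commute with permutations of labels carrying the same root, so they act on $F_\beta$. In particular we obtain
$$P=P_{\lambda,\mu}:\quad f_{u(\sigma)}\longmapsto\sum_\tau p_{\tau\sigma}f_{u(\tau)} .$$

On $F_\beta$, the matrices $S$ and $\tilde S$ are nonzero multiples, independent of $\lambda$, of the Gram matrices of the classical and quantum Shapovalov forms on the vectors $f_{u_k}\cdots f_{u_1}v_\lambda$. To see this, commute the $e$'s to the right. Each matching of the letters contributes the product defining $S_{\sigma\tau}$ or $\tilde S_{\sigma\tau}$.

On $U_{0,\beta}$ and $U_{s,\beta}$ these forms have determinants
$$\prod_{\alpha,n}\ell_{\alpha,n}(\lambda)^{K(\beta-n\alpha)}\qquad\text{and}\qquad\prod_{\alpha,n}\big(\sin\pi s\ell_{\alpha,n}(\lambda)\big)^{K(\beta-n\alpha)}, \tag{5}$$
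up to nonzero factors independent of $\lambda$ [Sh, DK]. So for generic $\lambda$, their kernels in $F_\beta$ are the classical and quantum Serre ideals.

By (4), $P$ maps the first ideal into the second. By analytic continuation this holds for all weights, so $P$ induces
$$P:U_{0,\beta}\to U_{s,\beta}.$$

At every complex point of $\mathcal A$, the algebra $U$ specializes to a domain with graded dimension $K$, by the PBW theorem. Hence $U_\beta$ is free over $\mathcal A$. Fix a basis, and let $D_\beta(\lambda,\mu)$ be the determinant of $P$ in its specializations.

The substitution $t\mapsto1-t$ exchanges the presentations $j=0$ and $j=k$. So reversal of words conjugates $P_{\lambda,\mu}$ to $P_{\mu,\lambda}$, and $D_\beta$ is symmetric.

**Proposition 6.** *There is a function $E_\beta(s)$, independent of $\lambda,\mu$, such that*
$$D_\beta(\lambda,\mu)=E_\beta(s)\,N_\beta^{K(\beta)}\prod_{\alpha,n}\big[A^\emptyset_{\alpha,n}(\lambda)A^\emptyset_{\alpha,n}(\mu)B_{\alpha,n}(\nu)\big]^{K(\beta-n\alpha)} .$$

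*Proof.* Put $\lambda'=-\nu-2\rho$, so that $-\ell_{\alpha,n}(\lambda')=(\nu+\rho,\alpha)+nd_\alpha$. We must show that
$$\mathcal E(\lambda,\mu)=D_\beta(\lambda,\mu)\prod_{\alpha,n}\left[\frac{\gamma(-\ell_{\alpha,n}(\lambda'))}{\gamma(\ell_{\alpha,n}(\lambda))\,\gamma(\ell_{\alpha,n}(\mu))}\right]^{K(\beta-n\alpha)}$$
does not depend on the weights.

For generic $\lambda$, (4) shows that $Y$ maps $\operatorname{im}S=U_{0,\beta}^*$ into $\operatorname{im}\tilde S=U_{s,\beta}^*$. By (5), the determinant of this restriction is a constant times
$$D_\beta(\lambda,\mu)\prod_{\alpha,n}\big[\gamma(\ell_{\alpha,n}(\lambda))\,\gamma(-\ell_{\alpha,n}(\lambda))\big]^{-K(\beta-n\alpha)} .$$

The substitution $t\mapsto1/t$ replaces $\lambda$ by $\lambda'$ in $\Phi$. It reverses the order and the orientation of the loops. It sends $\pi_\tau\,dt$ to $(-1)^k\pi_{\bar\tau}\,dt$, where $\bar\tau$ is $\tau$ reversed. So reversal conjugates $Y(\lambda,\mu)$ to $Y(\lambda',\mu)$. Reversal is an involution preserving both Serre ideals. We obtain an identity of meromorphic functions
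$$\mathcal E(\lambda,\mu)=\pm\,\mathcal E(\lambda',\mu). \tag{6}$$

Take weights for which all $|x_{ab}|<\epsilon$, and a real strictly dominant weight $b$. Consider $z\mapsto\mathcal E(\lambda-zb/s,\mu)$. Its varying gamma factors pair into ratios
$$\frac{\Gamma(1+a+(b,\alpha)z)}{\Gamma(1+a'+(b,\alpha)z)},\qquad a,a'=O(\epsilon).$$
By Lemma 4(1) and Stirling's formula, the function is holomorphic and polynomially bounded for $\operatorname{Re}z\ge0$. Since $\lambda'$ moves in the opposite direction, (6) gives the same for $\operatorname{Re}z\le0$. Hence it is a polynomial in $z$.

By Lemma 4(2), it is $o(z)$ on the positive axis when $\epsilon$ is small, so it is constant. The directions $b$ span, so $\mathcal E$ is independent of $\lambda$. By symmetry it is independent of $\mu$. ∎

## 4. Proof of Theorem 1

Write $a\doteq b$ if $a/b$ is a unit of $\mathcal A$ independent of the free parameters.

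**The complex.** For a reduced expression $w=s_{i_l}\cdots s_{i_1}\in W_I$, put
$$\theta_w=f_{i_1}^{n_1}\cdots f_{i_l}^{n_l},\qquad n_j=\langle s_{i_{j-1}}\cdots s_{i_1}(\lambda+\rho),\alpha_{i_j}^\vee\rangle .$$
This is the singular vector of weight $w\cdot\lambda$, read backwards. The numbers $n_jd_{i_j}$ are the $(\lambda+\rho,\alpha)$ with $\alpha>0>w\alpha$. Define $\theta'_{w'}$ from $\mu$ and $w'\in W_J$ in the same way, but read forwards.

The BGG resolution is exact at $q=1$ and at every $q$ that is not a root of unity [HK]. Its differentials are signed inclusions. Tensoring the right and left versions over $U$ gives a complex
$$\mathcal B=\bigoplus_{w\in W_I,\ w'\in W_J}(\theta_wU\theta'_{w'})_\beta,\qquad (\theta_wU\theta'_{w'})_\beta\cong U_{\beta(w,w')},$$
where $\beta(w,w')=w\cdot\lambda+w'\cdot\mu-\nu$. It is graded by the total length of $w$ and $w'$, and its zeroth homology is $H$. Multiplication by a monomial is injective in every specialization. So the summands are saturated in $U_\beta$, and the inclusions are defined over $\mathcal A$.

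We claim that, for $m\ge1$, every specialization of $\mathcal B$ is exact in positive degrees. Replacing the free parameters by large integers, and $I,J$ by the full index set, does not change $\mathcal B$. So we may assume that $V_1,V_2$ are finite-dimensional. Then $m\ge1$ forces $\nu$ to be dominant.

By the tensor identity for Hopf algebras, the homology is
$$\operatorname{Tor}_i^U(V_1^{\mathrm{op}},V_2)_\beta\cong\operatorname{Tor}_i^U(\mathbb C,V_1\otimes V_2)_\nu .$$
By complete reducibility and the BGG resolution, the weights of the last Tor have the form $w\cdot\zeta$, with $\zeta$ dominant and $w$ of length $i$. For $i>0$ these are not dominant, which proves the claim.

It follows that $H$ is free of rank $m=c(\lambda,\mu,\nu)$, and that $\mathcal B\to H\to0$ is split exact over $\mathcal A$.

**The period map on the complex.** If $n=\lambda_i+1$ is a positive integer, Lemma 5 says that
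$$P_{\lambda,\mu}(f_i^ny)=g_n(sd_i)\,f_i^n\,P_{s_i\cdot\lambda,\mu}(y),\qquad g_n(sd_i)\doteq\frac{\gamma(d_i)^n}{\gamma(nd_i)} .$$
By symmetry the same holds on the right, with $\mu$. Iterating,
$$P_{\lambda,\mu}(\theta_w\,y\,\theta'_{w'})=g_wg'_{w'}\,\theta_w\,P_{w\cdot\lambda,w'\cdot\mu}(y)\,\theta'_{w'},$$
where
$$g_w\doteq N_{\lambda-w\cdot\lambda}\prod_{\alpha>0>w\alpha}\gamma((\lambda+\rho,\alpha))^{-1},$$
and likewise for $g'_{w'}$. Thus $P$ is a map between the specializations of $\mathcal B$ at $0$ and at $s$. By split exactness,
$$\det(P|H)\doteq\prod_{w,w'}\Big[(g_wg'_{w'})^{K(\beta(w,w'))}\,D_{\beta(w,w')}(w\cdot\lambda,w'\cdot\mu)\Big]^{\varepsilon(w)\varepsilon(w')}. \tag{7}$$
The unit here comes from the determinant of the based exact complex $\mathcal B\to H\to0$.

**Simplification.** Insert Proposition 6 into (7). The factors $N$ and $B$ give the corresponding factors of $G$ directly.

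Next consider the factors $A^\emptyset_{\alpha',n}(w\cdot\lambda)$. Group them by the positive root $\alpha=\pm w^{-1}\alpha'$. If $\alpha\notin R_I^+$, the sign is always $+$, and we obtain $A^I_{\alpha,n}(\lambda)^{c(\lambda-n\alpha,\mu,\nu)}$.

Now let $\alpha\in R_I^+$. Put $h=\langle\lambda+\rho,\alpha^\vee\rangle$, write $\{n\}=\gamma(nd_\alpha)$, and set
$$\phi_n=\sum_{w\in W_I,\ w\alpha>0}\ \sum_{w'\in W_J}\varepsilon(w)\varepsilon(w')\,K\big(w\cdot(\lambda-n\alpha)+w'\cdot\mu-\nu\big).$$
Pair each $w$ satisfying $w\alpha>0$ with $ws_\alpha$. The total contribution of $\alpha$ is
$$\{h\}^{\phi_h}\prod_{n\ge1}\left(\frac{\{h-n\}}{\{n\}}\right)^{\phi_n}\left(\frac{\{-h-n\}}{\{n\}}\right)^{-\phi_{h+n}},$$
where the prefactor comes from the $g_w$. Collect the factors by their exponent.

- Those with exponent $\phi_h$ cancel.
- Those with exponent $\phi_{h+n}$, $n\ge1$, give $\dfrac{\{n\}\{-n\}}{\{h+n\}\{-h-n\}}$, which is a unit.
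- The rest give $\prod_{0<n<h}\{n\}^{\phi_{h-n}-\phi_n}$.

Since $s_\alpha\cdot(\lambda-n\alpha)=\lambda-(h-n)\alpha$, we have $\phi_n-\phi_{h-n}=c(\lambda-n\alpha,\mu,\nu)$. So we again get the factors $A^I$ of $G$. The same computation applies to $\mu$. Therefore
$$\det(P|H)\doteq G(\lambda,\mu)\prod_{w,w'}E_{\beta(w,w')}^{\,\varepsilon(w)\varepsilon(w')}, \tag{8}$$
where $E_\beta=1$ for $\beta=0$ and for $\beta$ outside the positive cone.

**The constants.** Take $I=\{1,\dots,r\}$, $\lambda=0$, $J=\emptyset$ and $\beta\ne0$. Then $\mathcal B$ is a nonzero degree of the BGG resolution of the trivial module. It is exact, so (8) holds with left side $1$.

In this case $G=1$, for two reasons. First, for $0<n<\langle\rho,\alpha^\vee\rangle$, the integral weight $\rho-n\alpha$ is shorter than $\rho$, hence singular. So $c(-n\alpha,\mu,\nu)=0$. Second, $c(0,\mu,\nu)=0$ and
$$c(0,\mu-n\alpha,\nu)=c(0,\mu,\nu+n\alpha)=\delta_{\beta,n\alpha},$$
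while $A^\emptyset_{\alpha,n}(\mu)B_{\alpha,n}(\mu-n\alpha)=1$.

Thus $\prod_wE_{\beta+w\cdot0}^{\varepsilon(w)}\doteq1$. Induction on the height gives $E_\beta\doteq1$ for all $\beta$.

Returning to general $I,J$, we get $\det(P|H)\doteq G$. Both sides equal $1$ at $s=0$. Multiplying one basis vector of $H$ by their ratio gives equality. ∎

## 5. Proof of Theorem 2

It remains to pass from logarithmic forms to $dt$.

**Proposition 7.** *For every $C\in U_{s,\beta}^*$, the following holds in $M_\lambda^*\otimes M_\mu^*$:*
$$\Big(\int_C\Phi^s\,dt\Big)\,v_\lambda^*\otimes v_\mu^*=(k-s\Lambda)^{-1}e^{(2)}\cdots(1-s\Lambda)^{-1}e^{(2)}\,\psi_{C\circ P}.$$

*Proof.* Both sides continue meromorphically in the weights. So take them generic, with $\operatorname{Re}x_{a,k+1}$ large. The rows of $\tilde S$ span $U_{s,\beta}^*$, so by (3) we may take $C$ to be a loop cycle.

Place $M_\lambda,M_\mu,M_0$ at $(z_1,z_2,z_3)=(0,z,Z)$, with $Z$ large, and scale the loops by $z$. Consider
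$$\omega=\sum\ \bigotimes_{j=1}^3\frac{f_{a_l}\cdots f_{a_1}v_j}{(t_{a_1}-z_j)(t_{a_2}-t_{a_1})\cdots(t_{a_l}-t_{a_{l-1}})}.$$
The sum is over all distributions of the labels into three ordered lists $(a_1,\dots,a_l)$, and $f_a$ is the generator attached to the label $a$. Let $\Phi_z$ be $\Phi$ with $1-t_a$ replaced by $z-t_a$.

By [SV1], the function $\mathbf u=z^{s(\lambda,\mu)}\oint\Phi_z^s\,\omega\,dt$ satisfies the KZ equation
$$\partial_z\mathbf u=s\Big(\frac{\Omega_{12}}z+\frac{\Omega_{23}}{z-Z}\Big)\mathbf u, \tag{9}$$
where $\Omega$ is the Casimir tensor. There are no boundary terms, because the exponents at $z$ are large.

Let $\chi_d$ be the functional on $M_0$ equal to $1$ on all monomials $f_{i_1}\cdots f_{i_d}v$ and to $0$ in other heights. Apply it to the third factor. By (2), the limit
$$\mathbf u_d=\lim_{Z\to\infty}(-Z)^d\chi_d\mathbf u$$
exists, locally uniformly in $z$. Here $\mathbf u_0$ is the two-point logarithmic integral, and $\mathbf u_k(1)=\big(\int_C\Phi^sdt\big)v_\lambda\otimes v_\mu$.

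Write $\Omega_{23}$ as $\sum_{\alpha>0}e_\alpha\otimes f_\alpha$ plus terms in $\mathfrak g\otimes\mathfrak b_+$. We have $\chi_df_\alpha=\chi_{d-1}$ for simple $\alpha$, and $\chi_df_\alpha=0$ otherwise.

The terms in $\mathfrak g\otimes\mathfrak b_+$ disappear in the limit. To see this, mark the labels by commuting variables of square zero. By (1), the generating series of the third factor of $\omega$ is group-like. It is $1+O(1/Z)$, so it is the exponential of an $\mathfrak n_-$-valued element of size $O(1/Z)$. Modulo PBW degree less than $d$, it is therefore $O(Z^{-d})$. The algebra $\mathfrak b_+$ preserves the PBW filtration of $M_0$, and $\chi_d$ vanishes in PBW degree less than $d$. The additional factor $1/(z-Z)$ in (9) now kills these terms.

Consequently
$$\partial_z\mathbf u_d=\frac sz\,\Omega_{12}\mathbf u_d+s\,e^{(2)}\mathbf u_{d-1}.$$
The function $\mathbf u_d$ is homogeneous in $z$ of degree
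$$d+\tfrac s2\big[(\nu,\nu+2\rho)-(\lambda,\lambda+2\rho)-(\mu,\mu+2\rho)\big].$$
At $z=1$ this gives
$$(d-s\Lambda)\,\mathbf u_d=s\,e^{(2)}\mathbf u_{d-1}.$$

Finally, apply the Shapovalov homomorphism $M_\lambda\otimes M_\mu\to M_\lambda^*\otimes M_\mu^*$. By (2), used at both endpoints, the two-point version of $\omega$ pairs with $f_{u_j}\cdots f_{u_1}v_\lambda\otimes f_{u_{j+1}}\cdots f_{u_k}v_\mu$ to give
$$(-1)^js^{-k}\sum_{u(\sigma)=u}\eta_{\sigma,j}.$$
So $s^k\mathbf u_0(1)$ maps to $\psi_{C\circ P}$. Iterating the recursion proves the proposition. ∎

Now let $m=1$, and let $C$ be dual to the basis in Theorem 1. Then $C\circ P=G\,C_0$, and Proposition 7 gives $\int_C\Phi^sdt=GQ$. Setting $s=0$ gives $Q(0)=\operatorname{vol}C\in\mathbb Q$.

To see that this number is nonzero, we use [KL]. The characters $u\mapsto\dim 1_uL$ of the simple Khovanov–Lauda–Rouquier modules $L$ form a basis of $U_{0,\beta}^*$. The annihilator of each $f_i^nU_0$, and of each $U_0f_i^n$, is spanned by a subset of this basis. Hence the line $H_0^*$ is spanned by one such character. Its values are nonnegative and not all zero, so $\operatorname{vol}C\ne0$.

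For fixed weights, factor $Q(s)=Q(0)\prod_j(1+a_js)^{\pm1}$ and use $1+as=\Gamma(2+as)/\Gamma(1+as)$. This proves Theorem 2. ∎

## 6. Proof of Theorem 3

The functional $\mathbf 1$, equal to $1$ on every word, kills the classical Serre ideal. For generic $\lambda$, put $y=S^{-1}\mathbf 1\in U_{0,\beta}$. By (4), $\tilde SPy=Y\mathbf 1$. Using (2), (3), Theorem 1 and analytic continuation, we get
$$\int_C\Phi^s\frac{dt}{t_1\cdots t_k}=C(Py)=G(\lambda,\mu)\,C_0(y). \tag{10}$$
The function $(-s)^kC_0(y)$ is rational in $\lambda$ and independent of $s$. We determine it in three steps.

*Its degree is at most $-k$.* Use a PBW basis. In the Shapovalov matrix, the row of a product of $l$ root vectors has degree at most $l$ in $\lambda$. By (5), the degree of the determinant is the sum of all these $l$. The functional $\mathbf 1$ is supported on the unique basis monomial with $l=k$. Cramer's rule gives the bound.

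*Its poles are simple and lie on $\ell_{\alpha,n}=0$ with $(\alpha,n)\in\Sigma$.* At a generic point of $\ell_{\alpha,n}=0$, the kernel of $S$ contains the relevant weight space of the Verma submodule $M_{\lambda-n\alpha}$. That space has dimension $K(\beta-n\alpha)$, which is the order of vanishing in (5). So it is the whole kernel, and $S^{-1}$ has at most a simple pole, with residue mapping into it.

The residue of $y$ therefore has the form $\theta y'$, with $\theta$ of degree $n\alpha$. The number $C_0(\theta y')$ is the coordinate of $\theta y'v_\mu$ in the line $V_2[\mu-\beta]$. It vanishes unless $\mu-\beta+n\alpha$, the weight of $y'v_\mu$, is a weight of $V_2$.

*We have $|\Sigma|\le k$.* Replacing the free coordinates of $\mu$ by large integers, assume that $V_2$ is finite-dimensional. Put $\xi=\mu-\beta$. Replacing $\xi$ by $s_i\xi$ changes both $|\Sigma|$ and $k$ by $\langle\xi,\alpha_i^\vee\rangle$. So we may assume that $\xi$ is dominant.

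Define $K_x$ by $\sum_\eta K_x(\eta)e^\eta=\prod_{\alpha>0}(1-xe^\alpha)^{-1}$. Lusztig's polynomial
$$\sum_w\varepsilon(w)K_x(w\cdot\mu-\xi)$$
has nonnegative coefficients [Lu, Ka]. It is monic of degree $k$, and its value at $1$ is $\dim V_2[\xi]=1$. Hence it equals $x^k$. Differentiating at $x=1$ gives
$$k=\sum_{\alpha,n}\dim V_2[\xi+n\alpha]\ge|\Sigma| .$$

The integral (10) is not identically zero. The three steps therefore force $|\Sigma|=k$ and
$$C_0(y)=\mathrm{const}\cdot\prod_{(\alpha,n)\in\Sigma}\big(-s\,\ell_{\alpha,n}(\lambda)\big)^{-1}.$$
Replace $\lambda$ by $\lambda-\kappa\rho^\vee$ in (10). This multiplies $\Phi^s$ by $t_1\cdots t_k$. Since $I=\emptyset$, we have $c(\lambda-n\alpha,\mu,\nu)=c(\lambda,\mu,\nu+n\alpha)$, so $G(\lambda-\kappa\rho^\vee,\mu)\to1$ as $s\to0$. This limit fixes the constant. ∎

## 7. Two examples

**Extremal weights in every type.** Let $I=\emptyset$, let $V_2$ be finite-dimensional, and let $\beta=\mu-w\mu$ for any Weyl group element $w$. Put
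$$p_\alpha=-\langle w\mu,\alpha^\vee\rangle,\qquad z_\alpha=\operatorname{ht}\alpha-s(\lambda+\rho,\alpha).$$
The factors $A^J$ drop out, because their exponents are, up to sign, multiplicities of $w\mu$ in modules of highest weight less than $\mu$. The other factors telescope, since weight multiplicities are symmetric along root strings. Theorem 3 becomes
$$\int_C\Phi^sdt=\operatorname{vol}C\,\prod_i\Gamma(1-sd_i)^{k_i}\prod_{\alpha>0,\ p_\alpha>0}\left[\frac{\Gamma(1+z_\alpha+p_\alpha d_\alpha s)}{\Gamma(1+z_\alpha)}\prod_{n=1}^{p_\alpha}\frac{\operatorname{ht}\alpha}{z_\alpha+nd_\alpha s}\right].$$

**A check with $I$ and $J$ both nonempty.** Take type $C_2$ with $\alpha_1$ short, and let $\omega_1$ be the first fundamental weight. Let $I=J=\{2\}$, $\lambda=a\omega_1$, $\mu=b\omega_1$ and $\beta=2\alpha_1+\alpha_2$. The admissible chains are the multiples of $\Delta_{(1,2,1)}$. With $h=a+b+1$, the definition of $G$ gives
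$$G=\frac{\gamma(1)\gamma(2)^2}{\gamma(4)}\cdot\frac{\gamma(a)\gamma(2a+2)}{\gamma(a+1)}\cdot\frac{\gamma(b)\gamma(2b+2)}{\gamma(b+1)}\cdot\frac{\gamma(h)}{\gamma(h+1)\gamma(2h)} .$$
This integral can also be computed directly. Integrating out the middle variable leaves a two-dimensional Selberg integral, and the duplication formula gives
$$\int_{\Delta_{(1,2,1)}}\Phi^sdt=G\cdot\frac{(1-2(a+1)s)(1-2(b+1)s)}{(1-4s)(1-2hs)(3-2hs)(1-(h+1)s)(2-(h+1)s)} .$$
The quotient by $G$ is rational with value $1/3!$ at $s=0$, as Theorem 2 predicts.
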